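\documentclass[a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\fp}{\operatorname{fp}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dn}{\partial_{\mathbf n}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\ww}{\mathsf{w}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
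\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title{Counting statistics near hard edges of random normal matrices:\\ complete asymptotics without rotation invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the determinantal Coulomb gas with $n$ points in a general potential, conditioned to avoid a set $G$ whose boundary is smooth and lies in the bulk. No symmetry is assumed, and $G$ may split the gas into any number of components. We count the points in each component and in layers of width of order $\frac1n$ along $\partial G$, and we expand the logarithm of the joint moment generating function to all orders. The expansion starts with
\[
C_1n+C_2\ln n+C_3+\mathcal F_n+\frac{C_4}{\sqrt n}+\bigO\Big(\frac{\ln n}{n}\Big),
\]
and these five terms are computed explicitly. The constant $C_3$ contains a Dirichlet integral over $G$, and $\mathcal F_n$ is given by a Riemann theta function. The error term is optimal. Such expansions were previously known only for rotation-invariant models, with an error $\bigO(n^{-3/5})$ at best.
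\end{abstract}

\section{Introduction and statement of results}

Precise results on counting statistics near a hard wall have so far relied on rotation invariance, which turns the moment generating function into a product of $n$ one-dimensional integrals. After their work \cite{ACCL1} on the one-component case, Ameur, Charlier, Cronvall and Lenells \cite{ACCL2} considered the Mittag-Leffler ensemble with an annulus removed. For disks whose boundaries are within $\bigO(\frac1n)$ of the wall, they showed that the moment generating function equals
\begin{equation}\label{old}
\exp\Big(C_1n+C_2\ln n+C_3+\mathcal F_n+\frac{C_4}{\sqrt n}+\bigO(n^{-\frac35})\Big),
\end{equation}
where $\mathcal F_n$ involves the Jacobi theta function. Noda \cite{Noda} treated a general class of radial potentials, up to the term of order $1$ and with an error $\bigO(n^{-1/12}(\ln n)^3)$. That work also covers other regimes and the partition function, which are not considered here. Without symmetry, Cronvall and Wennman \cite{CW} found the scaling limit of the correlation kernel when the potential is real-analytic and the wall is an analytic Jordan curve. This is information at the level of the leading term in \eqref{old}.

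In this paper we remove the symmetry assumption from \eqref{old}, allow any number of components, and continue the expansion to all orders. We consider the probability density
\begin{equation}\label{model}
\frac{1}{n!\mathcal Z_n}\prod_{1\le j<k\le n}|z_k-z_j|^2\prod_{j=1}^nh(z_j)e^{-nQ(z_j)},\qquad z_1,\dots,z_n\in\C\setminus G,
\end{equation}
under the following assumptions.
\begin{itemize}
\item[(A1)] $Q:\C\to\R\cup\{+\infty\}$ is lower semicontinuous, finite on a set of positive area, and satisfies $\liminf_{z\to\infty}Q(z)/\ln|z|>2$. We let $\mu$ be the probability measure minimizing $\iint\ln\frac1{|z-w|}d\mu\,d\mu+\int Q\,d\mu$, and $S$ its support.
\item[(A2)] $G\neq\emptyset$ is a bounded open set with $C^\infty$ boundary, and $\partial G$ lies in the interior of $S$. Near $\partial G$, the function $Q$ is $C^\infty$ and $\Delta Q:=4\partial\bar\partial Q>0$.
\item[(A3)] $h\ge0$ is measurable, it is $C^\infty$ and positive near $\partial G$, and $h(z)\le C(|z|^{-2\gamma}+|z|^C)$ for some $C>0$ and $\gamma\in[0,1)$.
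\end{itemize}
The model of \cite{ACCL2} corresponds to
\begin{equation}\label{ML}
Q=|z|^{2b},\quad h=|z|^{2\alpha},\quad G=\{\rho_1<|z|<\rho_2\},\qquad b>0,\ \alpha>-1,\ 0<\rho_1<\rho_2<b^{-\frac1{2b}}.
\end{equation}

Let $\Omega_0,\dots,\Omega_g$, $g\ge0$, be the components of $\C\setminus G$, with $\Omega_0$ unbounded. We orient $\partial G$ with $G$ on its left. We write $\mathbf n$ for the unit normal pointing out of $G$, and $\kappa$ for the signed curvature, which is positive if $G$ is a disk. If $\phi$ is a function on $\partial G$, then $\phi^G$ is its harmonic extension to $G$. Set
\[
H=Q^G,\qquad \eta=\dn(Q-H),\qquad d\nu=\frac{\eta}{4\pi}|dz|\quad\text{on }\partial G.
\]
Then $\eta>0$, and $\mu_h=\mu|_{\C\setminus G}+\nu$ is the measure obtained by sweeping $\mu$ out of $G$; see Appendix \ref{app:bal}. We write $\tau=(\tau_1,\dots,\tau_g)$, where $\tau_k=\mu_h(\Omega_k)$.

We now describe the hard edge regime. Fix $m\ge1$ and functions $0\le d_1\le\dots\le d_m$ in $C^\infty(\partial G\times[0,\epsilon_0])$ such that $d_\ell(z,0)=0$. Define the layers
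\[
L_\ell=\{z+s\,\mathbf n(z):z\in\partial G,\ 0\le s<d_\ell(z,\tfrac1n)\},\qquad \ell=1,\dots,m,
\]
and define functions $t_\ell\ge0$ and $\hat t_\ell$ on $\partial G$ by
\[
\eta\Big(d_\ell(\cdot,\tfrac1n)-\frac\kappa2d_\ell(\cdot,\tfrac1n)^2\Big)=\frac{t_\ell}{n}+\frac{\hat t_\ell}{n^2}+\bigO(n^{-3}).
\]
The letter $\Gamma$ always denotes a component of $\partial G$, and $L_{\ell,\Gamma}$ is the part of $L_\ell$ along $\Gamma$. With $\mathrm N(A)=\#\{j:z_j\in A\}$, the object of this paper is
\begin{equation}\label{mgf}
\cE_n=\mathbb E\bigg[\exp\bigg(\sum_{k=1}^gv_k\mathrm N(\Omega_k)+\sum_\Gamma\sum_{\ell=1}^mu_{\ell,\Gamma}\mathrm N(L_{\ell,\Gamma})\bigg)\bigg].
\end{equation}
Let $1_k$ be the indicator function of $\partial\Omega_k$. We regard the parameters as locally constant functions on $\partial G$, namely $\mathsf v=\sum_kv_k1_k$ and $u_\ell|_\Gamma=u_{\ell,\Gamma}$. They range over the convex set $\mathcal U$ defined by
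\[
|\im\mathsf v|+|\im u_1|+\dots+|\im u_m|<\tfrac\pi2\quad\text{on }\partial G.
\]

The coefficients of the expansion are built from the following functions on $\partial G$, where $y\in[0,1]$ and primes are $y$-derivatives:
\begin{gather*}
\omega_\ell=e^{u_\ell+\dots+u_m}-e^{u_{\ell+1}+\dots+u_m},\qquad \T(y)=1+\sum_{\ell=1}^m\omega_\ell(1-e^{-t_\ell y}),\qquad \T_j=\sum_{\ell=1}^m\omega_\ell t_\ell^j,\\
\cc=\frac{\Delta Q}{2\eta^2},\qquad \cc_3=\frac{\cc}{3\eta}(2\kappa+\dn\ln\Delta Q),\qquad \ff=\mathsf v+\ln\T(1),\\
\mathsf g(y)=\frac1{\T(y)}\bigg(\frac{2\cc}{y}\T'(y)-\cc\,\T''(y)+y\sum_{\ell=1}^m\omega_\ell\hat t_\ell e^{-t_\ell y}\bigg).
\end{gather*}
Since $\T(y)$ is a convex combination of $1$ and the numbers $e^{u_\ell+\dots+u_m}$, we have $\re\T(y)>0$ on $\mathcal U$. We also need some global quantities:
\[
\cD(\phi,\psi)=\frac1{4\pi}\int_G\nabla\phi^G\cdot\nabla\psi^G\,d^2z,\qquad \lambda[\phi]=\big(\cD(1_k,\phi)\big)_{k=1}^g,\qquad \B=\big(\cD(1_j,1_k)\big)_{j,k=1}^g.
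\]
The matrix $\B$ is positive definite. The Riemann theta function with period matrix $2\pi i\B$ is
\begin{equation}\label{theta}
\Theta(\lambda)=\sum_{k\in\Z^g}e^{-2\pi^2k\cdot\B k+2\pi ik\cdot\lambda}=\frac1{\sqrt{\det(2\pi\B)}}\sum_{x\in\Z^g}e^{-\frac12(x-\lambda)\cdot\B^{-1}(x-\lambda)},
\end{equation}
where the second equality is Poisson summation, and $\Theta=1$ if $g=0$. Finally, let
\[
\Lambda_n=n\tau+\lambda[\ln(h/\eta)].
\]

\begin{theorem}[Hard edge counting statistics for a general wall]\label{thm:main}
Assume {\rm(A1)--(A3)}. There are constants $C_{2,k},C_{4,k}$ and bounded $\Z^g$-periodic functions $\mathcal F^{(k)}$, $k\ge1$, all analytic in the parameters $(u,v)\in\mathcal U$, such that for every fixed $K\ge1$
\begin{equation}\label{main}
\ln\cE_n=C_1n+C_2\ln n+C_3+\mathcal F_n+\frac{C_4}{\sqrt n}+\sum_{k=1}^{K-1}\frac1{n^k}\Big(C_{2,k}\ln n+\mathcal F^{(k)}(n\tau)+\frac{C_{4,k}}{\sqrt n}\Big)+\bigO\Big(\frac{\ln n}{n^K}\Big)
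\end{equation}
as $n\to+\infty$, uniformly on compact subsets of $\mathcal U$. Here
\begin{align*}
C_1={}&v\cdot\tau+\int_{\partial G}\int_0^1\ln\T(y)\,dy\,d\nu,\qquad\qquad C_2=\int_{\partial G}\cc\,\T_1\,d\nu,\\
C_3={}&\frac12\cD(\ff,\ff)+\cD\Big(\ff,\ln\frac h\eta\Big)-\frac1{4\pi}\int_{\partial G}(\kappa+\dn\ln h)\ln\T(1)\,|dz|\\
&+\int_{\partial G}\bigg\{\cc\,\T_1\ln\frac\pi\cc+\int_0^1\Big(\mathsf g(y)-\frac{2\cc\,\T_1}y\Big)dy\bigg\}d\nu,\\
C_4={}&-4\,\mathcal I\int_{\partial G}\cc^{3/2}\Big(\T_2+\T_1^2+\frac{3\cc_3}{2\cc^2}\T_1\Big)d\nu,\qquad\qquad \mathcal F_n=\ln\frac{\Theta(\Lambda_n+\lambda[\ff])}{\Theta(\Lambda_n)},
\end{align*}
and
\[
\mathcal I=\int_\R\Big\{\frac{Ye^{-Y^2}}{\sqrt\pi\operatorname{erfc}(Y)}-1_{Y>0}\Big(Y^2+\frac12\Big)\Big\}dY.
\]
In $\ln\cE_n$ and $\mathcal F_n$, the logarithms are the analytic branches on $\mathcal U$ that vanish at the origin.
\end{theorem}

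\begin{remark}\label{rem:ML}
(The annulus.) In the case \eqref{ML} we have $g=1$ and $\tau_1=\frac{\rho_2^{2b}-\rho_1^{2b}}{2\ln(\rho_2/\rho_1)}$. The circle $|z|=\rho_k$ has $\nu$-mass $\sigma_k=|b\rho_k^{2b}-\tau_1|$. Let the layers along it be bounded by the circles
\begin{equation}\label{circles}
|z|^{2b}=\rho_k^{2b}\Big(1+(-1)^k\frac{b\,t_\ell}{\sigma_kn}\Big).
\end{equation}
These are the circles of \cite{ACCL2}, with rescaled $t_\ell$, and each disk count of \cite{ACCL2} equals $\mathrm N(\Omega_1)\pm\mathrm N(L_{\ell,\Gamma})$. On $|z|=\rho_k$,
\begin{equation}\label{MLdata}
\eta=\frac{2\sigma_k}{\rho_k},\quad\kappa=\frac{(-1)^k}{\rho_k},\quad\cc=\frac{b^2\rho_k^{2b}}{2\sigma_k^2},\quad\cc_3=\frac{(-1)^kb\,\cc}{3\sigma_k},\quad\hat t_\ell=-\frac{(-1)^kb\,t_\ell^2}{2\sigma_k}.
\end{equation}
Moreover $\B=\frac1{2\ln(\rho_2/\rho_1)}$ and $\Lambda_n=n\tau_1-\frac12-\alpha+\B\ln\frac{\sigma_2}{\sigma_1}$. With these values, $C_1,\dots,C_4$ and $\mathcal F_n$ reduce to the coefficients found in \cite{ACCL2}.
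\end{remark}

\begin{remark}
(Outer walls.) Suppose that $G$ is unbounded, with compact boundary, and that the other assumptions hold. Pick $o\ne0$ outside $\overline G$ and close to $\partial G$. The points $1/(z_j-o)$ have a density of the form \eqref{model} with a bounded hole, with potential $Q(o+\frac1z)+2\ln|z|$ and with factor $|z|^{-2}h(o+\frac1z)$. The growth conditions enter the proof only through Lemma \ref{lem:bal}. Up to a translation, that lemma holds for the new process, with $\check Q(o+\frac1z)+2\ln|z|$ in the role of the function $\check Q$ in its proof. Hence Theorem \ref{thm:main} applies after the inversion. Walls that have corners or meet $\partial S$ are not covered.
\end{remark}

Theta functions and discrete Gaussians are familiar from multi-cut models on the line \cite{BG}. In the plane, the Jacobi theta function was found in rotation-invariant models in \cite{Ch,ACC,ACCL2}. The next result extends the discrete Gaussian law of \cite{ACCL2} to all shapes and all $g$.

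\begin{corollary}[Numbers of points in the components]
As $n\to+\infty$, uniformly for $x\in\Z^g$,
\[
\mathbb P\big((\mathrm N(\Omega_1),\dots,\mathrm N(\Omega_g))=x\big)=\frac{e^{-\frac12(x-\Lambda_n)\cdot\B^{-1}(x-\Lambda_n)}}{\sqrt{\det(2\pi\B)}\,\Theta(\Lambda_n)}+o(1).
\]
\end{corollary}
\begin{proof}
For $u=0$, Theorem \ref{thm:main} gives $\cE_n=e^{v\cdot\Lambda_n+\frac12v\cdot\B v+o(1)}\Theta(\Lambda_n+\B v)/\Theta(\Lambda_n)$. By \eqref{theta}, this is $1+o(1)$ times the moment generating function of the stated discrete Gaussian. Translate both laws by $-\lfloor\Lambda_n\rfloor$. Along any subsequence for which $\Lambda_n-\lfloor\Lambda_n\rfloor$ converges, they converge to the same law on $\Z^g$, and the claim follows.
\end{proof}

By Cauchy's formula, \eqref{main} can be differentiated in the parameters, so every joint cumulant has a complete expansion. We record two consequences.

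\begin{corollary}[Fluctuations in the layers]
The random variables
\[
\frac1{\sqrt n}\Big(\mathrm N(L_{\ell,\Gamma})-n\int_\Gamma\int_0^1(1-e^{-t_\ell y})\,dy\,d\nu\Big)
\]
converge jointly to centered Gaussians. The limits are independent for different $\Gamma$. For the same $\Gamma$ and $\ell\le k$, their covariance is $\int_\Gamma\int_0^1(1-e^{-t_\ell y})e^{-t_ky}dy\,d\nu$. If $\Gamma\ne\Gamma'$, $\phi=(1-e^{-t_\ell})1_\Gamma$ and $\psi=(1-e^{-t_k})1_{\Gamma'}$, then
\[
\operatorname{Cov}\big(\mathrm N(L_{\ell,\Gamma}),\mathrm N(L_{k,\Gamma'})\big)=\cD(\phi,\psi)+\lambda[\phi]\cdot\nabla^2\ln\Theta(\Lambda_n)\,\lambda[\psi]+\bigO\Big(\frac{\ln n}n\Big).
\]
\end{corollary}
\begin{proof}
For the first claim, take $v=0$ and $u_{\ell,\Gamma}=is_{\ell,\Gamma}/\sqrt n$ in \eqref{main}, expand $C_1$ to second order and use L\'evy's theorem. For the second, apply $\partial_{u_{\ell,\Gamma}}\partial_{u_{k,\Gamma'}}$ at the origin with $K=1$. Only $\frac12\cD(\ff,\ff)$ and $\mathcal F_n$ contribute.
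\end{proof}

The last corollary identifies the true size of the error in \eqref{old}. It is proved at the end of Section \ref{sec:proof}.

\begin{corollary}[Optimality of the error term]\label{cor:opt}
In the setting of \eqref{ML} and \eqref{circles}, the error in \eqref{old} equals $C_{2,1}\frac{\ln n}n+\bigO(\frac1n)$, where
\[
C_{2,1}=-\sum_{k=1}^2\Big[(-1)^kb\,\cc\,(\T_2+\T_1^2)+\sigma_k\cc^2(\T_3+3\T_1\T_2+2\T_1^3)\Big]_{|z|=\rho_k}.
\]
This function of $u$ does not vanish identically unless all $t_\ell$ are zero.
\end{corollary}

\medskip\noindent\textbf{Outline of proof.}
Let $\mathcal P_n$ be the space of polynomials of degree less than $n$. Put $\omega=\exp(\sum v_k1_{\Omega_k}+\sum u_{\ell,\Gamma}1_{L_{\ell,\Gamma}})$ and
\[
\ww=\omega he^{-nQ}1_{\C\setminus G},\qquad\langle p_1,p_2\rangle=\int p_1\overline{p_2}\,\ww\,d^2z,\qquad\|p\|^2=\int_{\C\setminus G}|p|^2he^{-nQ}d^2z.
\]
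On compact subsets of $\mathcal U$ we have $\re\langle p,p\rangle\ge c\|p\|^2$. Thus every antilinear functional $\mathcal L$ on $\mathcal P_n$ has a unique \emph{representer} $p_{\mathcal L}\in\mathcal P_n$, for which
\begin{equation}\label{rep}
\langle p_{\mathcal L},p\rangle=\mathcal L(p)\quad\text{for all }p\in\mathcal P_n,\qquad\|p_{\mathcal L}\|\le C\|\mathcal L\|.
\end{equation}
Let $\K(\cdot,z)$ be the representer of $p\mapsto\overline{p(z)}$. By Andr\'eief's identity, $\cE_n$ is a constant multiple of $\det(\langle z^j,z^k\rangle)_{j,k=0}^{n-1}$. Hence $\cE_n\ne0$ on $\mathcal U$, and Jacobi's formula gives
\begin{equation}\label{diffid}
\partial_{v_k}\ln\cE_n=\int_{\Omega_k}\K(z,z)\ww\,d^2z,\qquad\partial_{u_{\ell,\Gamma}}\ln\cE_n=\int_{L_{\ell,\Gamma}}\K(z,z)\ww\,d^2z.
\end{equation}
We expand the point evaluation into Fourier modes along the wall, in a coordinate that makes $\nu$ uniform, and we construct the representer of each mode to all orders. The high modes are local. They produce all the logarithms and half-integer powers in \eqref{main}. The low modes are governed by a weighted Szeg\H o projection of $G$, and produce $\cD$ and $\Theta$. An exact identity for the Cauchy transform expresses the first integral in \eqref{diffid} through the low modes, so no asymptotics are needed away from $\overline G$.

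Correcting approximate solutions by H\"ormander's estimate is a standard technique; see \cite{HW1,CW}, and \cite{HW2} for hard edges with a fixed weight. The $\bar\partial$-primitive in Lemma \ref{lem:stokes} is in the spirit of \cite{Hed}, and the identity \eqref{ward} is related to the Ward identities of \cite{AHM}. The link between Szeg\H o kernels and theta functions is classical \cite{Fay}; we prove directly the form of it that we need.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The parameters are restricted to a compact subset of $\mathcal U$. All estimates are uniform in them, and in the variables $\theta,\xi,\beta$ introduced below. We set
\[
\delta=\tfrac1{100},\qquad X=n^{-\frac12+2\delta},
\]
and we truncate all series at a large order $M$ independent of $n$. A quantity is \emph{negligible} if, for every $A$, it is $\bigO(n^{-A})$ when $M$ is large enough. We write $\simeq$ for equality up to a negligible quantity.

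Given $\Gamma$, let $\sigma=\nu(\Gamma)$. Parametrize $\Gamma$ by $z(\theta)$, $\theta\in\R/2\pi\Z$, so that $d\nu=\sigma\frac{d\theta}{2\pi}$. Then $J:=|z'|=2\sigma/\eta$. Let $D=-i\partial_\theta$. By Borel's lemma there is a smooth map $z(x,\theta)$ with Taylor series $\sum_s\frac{x^s}{s!}D^sz(\theta)$ at $x=0$. It gives coordinates on a collar $|x|<x_0$ in which $G$ is $\{x<0\}$, and $\zeta=x+i\theta$ is holomorphic to infinite order on $\Gamma$. Let $\hat G$ be the union of $G$ and these collars, with $x_0$ small.

We have $Dz=J\mathbf n$, and the normal component of $D^2z$ is $J^2\kappa$. By the implicit function theorem, $L_{\ell,\Gamma}=\{0\le x<x_\ell(\theta,\frac1n)\}$ with $x_\ell$ smooth and
\[
2n\sigma x_\ell=t_\ell+\hat t_\ell/n+\bigO(n^{-2}).
\]
The Jacobian of the coordinates is $\mathrm{Jac}=J^2(1+2J\kappa x+\bigO(x^2))$.

Fix points $o_k\in\Omega_k$ outside the closure of $\hat G$. By Lemma \ref{lem:bal}, $H=2\re\cH$ with $\cH=\cH_0+\sum_{k=1}^g\tau_k\ln(z-o_k)$, where $\cH_0\in C^\infty(\overline G)$ is holomorphic in $G$. We extend $\cH_0$, and hence $H$, smoothly to $\hat G$. Then $\bar\partial\cH$ vanishes to infinite order on $\partial G$, and so does $(\partial_x^2+\partial_\theta^2)(Q-H)-\mathrm{Jac}\,\Delta Q$. With $t=2n\sigma x$, it follows that
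\begin{equation}\label{q}
Q-H=2\sigma x+q(x,\theta),\qquad nq=\frac{\cc\,t^2}n+\frac{\cc_3t^3}{n^2}+\bigO\Big(\frac{t^4}{n^3}\Big),
\end{equation}
and $q$ is convex in $x$. For $x\ge0$ we define
\begin{equation}\label{W}
W=\ww\,e^{nH}\mathrm{Jac}=\omega\varrho\,e^{-2n\sigma x-nq},\qquad\varrho=h\,\mathrm{Jac}=h|_\Gamma J^2\Big(1+\frac{\varrho_1t}n+\bigO(x^2)\Big),\qquad\varrho_1=\frac{2\kappa+\dn\ln h}\eta.
\end{equation}
Note that $\omega=e^{\mathsf v}(1+\sum_\ell\omega_\ell1_{x<x_\ell})$ there.

Let $\beta\in[0,1)^g$ be the fractional part of $n\tau$, and let $\Xi=\prod_k(z-o_k)^{\beta_k}$. A \emph{section} is $\Xi^{-1}$ times a single-valued function. If $f_1,f_2$ are sections, then $f_1\overline{f_2}$ is single-valued. On $\Gamma$, sections have Fourier series in $e_\xi=e^{i\xi\theta}$, $\xi\in\beta_\Gamma+\Z$, where $\beta_\Gamma\in[0,1)$ is determined by $\beta$. We set $e_\xi=0$ on $\partial G\setminus\Gamma$ and
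\[
\mathcal J_\Gamma=\{\xi\in\beta_\Gamma+\Z:-n^{5\delta}\le\xi\le\xi_{\max}\},\qquad\xi_{\max}=n\sigma+n^{\frac12+\delta}.
\]
Throughout this section, $p$ is an arbitrary element of $\mathcal P_n$ with $\|p\|\le1$, and $f$ is the section $pe^{-n\cH}$ on $\hat G$. The function $\hat Q$ of Lemma \ref{lem:bal} equals $H$ in $G$ and $Q$ in $\hat G\setminus G$.

\begin{lemma}\label{lem:apriori}
{\rm(i)} On $\hat G$, the derivatives of $f$ of order $j\ge0$ are $\bigO(n^{j+1}e^{n(\hat Q-H)/2})$. In the collars, $(\partial_x-D)f=\bigO(n^2|x|^Ae^{n(\hat Q-H)/2})$ for every $A$.

{\rm(ii)} For $0\le x\le C/n$, we have $f(x,\theta)\simeq\frac1{2\pi}\sum_{\xi\in\mathcal J_\Gamma}e^{\xi\zeta}\int_\Gamma f\,\overline{e_\xi}\,d\theta$.
\end{lemma}
\begin{proof}
(i) We argue as in \cite[Section 2]{CW}. Where $\operatorname{dist}(z,G)\ge\frac1n$, the mean value inequality on a disk of radius $\frac1n$ gives $|p|^2\le Cn^2e^{nQ}$. On $\{\operatorname{dist}(z,G)<\frac1n\}$ we have $n(\hat Q-H)=\bigO(1)$, and $\ln|p|^2-nH+|z|^2$ is subharmonic for large $n$. By the maximum principle, $|p|\le Cne^{n\hat Q/2}$ in a neighborhood of the closure of $\hat G$. The remaining bounds follow from Cauchy's estimates on disks of radius $\frac1n$, since $\zeta$ and $\cH$ are holomorphic to infinite order on $\partial G$.

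(ii) Let $f_\xi(x)$ be the Fourier coefficients of $f(x,\cdot)$. By (i), the modes $|\xi|>n^2$ have a negligible sum. Also by (i), for $-x_0<x'\le n^{-1/2}$ and $x'_+=\max(x',0)$,
\[
f_\xi(x')=\bigO(ne^{n\sigma x'_+}),\qquad\frac d{dx'}\big(e^{-\xi x'}f_\xi(x')\big)=\bigO(n^2|x'|^Ae^{n\sigma x'_+-\xi x'}).
\]
If $\xi>\xi_{\max}$, integrate over $[x,n^{-1/2}]$. If $\xi<-n^{5\delta}$, integrate over $[-n^{-\delta},x]$. In both cases $f_\xi(x)=\bigO(ne^{-n^\delta/2}+n^{2-\delta A})$. If $\xi\in\mathcal J_\Gamma$, integration over $[0,x]$ gives $f_\xi(x)\simeq e^{\xi x}f_\xi(0)$.
\end{proof}

We call a Lipschitz section $F$ with compact support in $\hat G$ a \emph{quasipolynomial} if $\sup|\bar\partial(Fe^{n\cH})|e^{-n\hat Q/2}$ is negligible.

\begin{lemma}\label{lem:corr}
Let $F$ be a quasipolynomial. There is $p_F\in\mathcal P_n$ such that $\|Fe^{n\cH}-p_F\|\simeq0$, and $p_Fe^{-n\cH}\simeq F$ uniformly on $\{\operatorname{dist}(z,G)\le C/n\}$. If moreover $\langle Fe^{n\cH},p\rangle\simeq\mathcal L(p)$ uniformly in $p$, then $p_{\mathcal L}e^{-n\cH}\simeq F$ on the same set.
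\end{lemma}
\begin{proof}
We use H\"ormander's estimate \cite[Theorem 4.2.6]{Hor}: if $\psi\not\equiv-\infty$ is subharmonic in $\C$ and $a>0$, then $\bar\partial k=k_0$ has a solution with
\[
a\int|k|^2e^{-\psi}(1+|z|^2)^{-a}d^2z\le\int|k_0|^2e^{-\psi}(1+|z|^2)^{2-a}d^2z,
\]
provided the right-hand side is finite. Take $\psi=n\hat Q+2\gamma\ln|z|$, $a=1-\gamma$ and $k_0=\bar\partial(Fe^{n\cH})$. The right-hand side is negligible. The weight on the left is comparable to $|z|^{-2n-2}$ at infinity, so the entire function $p_F=Fe^{n\cH}-k$ lies in $\mathcal P_n$. By \eqref{dom}, $\|k\|\simeq0$. The pointwise claim follows from the Cauchy--Pompeiu bound $|k(z)|\le Cn\|k\|_{L^2}+\frac Cn\sup|k_0|$, with both norms taken on the disk of radius $\frac1n$ about $z$. Under the last hypothesis, \eqref{rep} gives $\|p_{\mathcal L}-p_F\|\simeq0$, and we apply Lemma \ref{lem:apriori}(i).
\end{proof}

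We next reduce the form $\langle\cdot,\cdot\rangle$ to the wall. For $0\le\xi\le\xi_{\max}$ and a smooth function $\varphi(\theta)$, define
\[
a_j(\theta,\xi)=\int_0^Xx^je^{2\xi x}W\,dx,\qquad\cA_\xi^{(j)}\varphi=\sum_{r+s=j}\frac{D^r(a_jD^s\varphi)}{r!\,s!},\qquad\cA_\xi=\sum_{j=0}^M\cA_\xi^{(j)},\qquad\tilde\varphi=\sum_{s=0}^M\frac{x^s}{s!}D^s\varphi.
\]
The extension $\tilde\varphi$ satisfies
\begin{equation}\label{ext}
(\partial_x-D)\tilde\varphi=-\frac{x^M}{M!}D^{M+1}\varphi.
\end{equation}
Let $E(x,\theta)=e^{2(\xi-n\sigma)x-nq}$, $E_*(\theta)=\max_{0\le x\le X}E\ge1$ and $\bar E(\theta)=\int_0^XE\,dx$. For $0\le x\le X$ we have $D^kE=\bigO(n^{4\delta k}E)$ and $\partial_x\ln E=\bigO(n)$. The functions $x_\ell$ and their $\theta$-derivatives are $\bigO(\frac1n)$, and $\re\omega\ge c$. Therefore
\begin{equation}\label{abounds}
cE_*/n\le\bar E\le E_*,\qquad|a_0|\ge c\bar E,\qquad D^ka_j=\bigO(X^jn^{4\delta k}\bar E).
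\end{equation}
Moreover,
\begin{equation}\label{tail}
E\le e^{-cn^{4\delta}}\quad\text{for }X/2\le x\le X.
\end{equation}
Fix a smooth cutoff $0\le\chi(x)\le1$, supported in $(-x_0,X)$ and equal to $1$ on $[-x_0/2,X/2]$, with $|\chi'|\le n$. We say that $\varphi$ is a \emph{$\xi$-amplitude} if $e^{i\xi\theta}\varphi$ is a smooth section on $\Gamma$ and $D^k\varphi=\bigO(n^{2+5\delta k}/E_*)$ for every $k$. For $\xi=0$ we have $E_*=1$.

\begin{lemma}\label{lem:stokes}
If $\varphi$ is a $\xi$-amplitude, then
\[
\int_0^{2\pi}\!\!\int_0^X\chi\,e^{\xi\zeta}\tilde\varphi\,\bar f\,W\,dx\,d\theta\simeq\int_\Gamma e^{i\xi\theta}(\cA_\xi\varphi)\bar f\,d\theta.
\]
\end{lemma}
\begin{proof}
Let $\phi=fe^{-\xi\zeta}$ and $Z=\tilde\varphi\varrho E$, so that the integrand on the left is $\chi\omega\bar\phi Z$. By Lemma \ref{lem:apriori}(i),
\begin{equation}\label{phib}
\phi=\bigO(nE^{-1/2}),\qquad(\partial_x-D)\phi=\bigO(n^2X^AE^{-1/2}).
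\end{equation}
By \eqref{tail} we may drop $\chi$. The integral is then a linear combination of integrals of $\bar\phi Z$ over regions $\{0\le x\le x_*(\theta)\}$, where $x_*\in\{X,x_1,\dots,x_m\}$. On such a region put
\[
Z_r(x,\theta)=\int_x^{x_*(\theta)}\frac{(x'-x)^r}{r!}Z(x',\theta)\,dx',\qquad P=\sum_{r=0}^MD^rZ_r.
\]
Since $Z_r$ vanishes to order $r+1$ on the curve $x=x_*$, we have $P=0$ there. Also $(\partial_x+D)P=-Z+D^{M+1}Z_M$. Integrating $(\partial_x+D)(\bar\phi P)$ over the region, we obtain
\begin{equation}\label{stokes}
\iint\bar\phi Z=\int(\bar\phi P)\big|_{x=0}\,d\theta+\iint\Big(\bar\phi\,D^{M+1}Z_M+P\,\overline{(\partial_x-D)\phi}\Big).
\end{equation}
We claim that
\begin{equation}\label{Zb}
D^kZ_r(x,\theta)=\bigO\big(n^{2+5\delta k}X^{r+1}E(x,\theta)^{1/2}\big).
\end{equation}
Suppose first that $x_*=X$. We have $D^kZ=\bigO(n^{2+5\delta k}E/E_*)$. For fixed $\theta$, the function $E$ is log-concave in $x$ and $E(0)=1$. For $0\le x\le x'$ this gives $E(x)\ge\min(1,E(x'))\ge E(x')/E_*$. The last quantity is at most $1$, so $E(x')/E_*\le E(x)^{1/2}$, and \eqref{Zb} follows. If $x_*=x_\ell$, then $E$ is comparable to $1$ on the region. In this case \eqref{Zb} follows from the substitution $x'=x+s(x_\ell-x)$, because each $x$-derivative of $Z$ costs a factor $\bigO(n)$ and comes with a derivative of $x_\ell$, which is $\bigO(\frac1n)$.

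By \eqref{phib} and \eqref{Zb}, the last integral in \eqref{stokes} is $\bigO(n^3(Xn^{5\delta})^{M+1}+n^4X^A)$, hence negligible. The boundary values $P|_{x=0}$ of the different regions combine to $\sum_{r,s\le M}\frac1{r!s!}D^r(a_{r+s}D^s\varphi)$. By \eqref{abounds}, the terms with $r+s>M$ are negligible.
\end{proof}

To solve $\cA_\xi\varphi\simeq1$, we set
\[
\varphi_\xi^{(0)}=\frac1{a_0},\qquad\varphi_\xi^{(k)}=-\frac1{a_0}\sum_{j=1}^k\cA_\xi^{(j)}\varphi_\xi^{(k-j)},\qquad\varphi_\xi=\sum_{k=0}^M\varphi_\xi^{(k)}.
\]
For a section $\phi$ on $\partial G$, let $F[\phi]$ be $e^{-n\cH}$ times the representer of $p\mapsto\int_{\partial G}\phi\bar f\,d\theta$.

\begin{lemma}[High modes]\label{lem:high}
If $\xi\in\mathcal J_\Gamma$ and $\xi>n^{5\delta}$, then $F[e_\xi]\simeq e^{\xi\zeta}\tilde\varphi_\xi$ for $0\le x\le C/n$ in the collar of $\Gamma$.
\end{lemma}
\begin{proof}
By \eqref{abounds} and induction,
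\begin{equation}\label{ampb}
D^j\varphi_\xi^{(k)}=\bigO\big((Xn^{4\delta})^kn^{4\delta j}/\bar E\big).
\end{equation}
Hence $\varphi_\xi$ is a $\xi$-amplitude and $\cA_\xi\varphi_\xi\simeq1$. By Lemmas \ref{lem:corr} and \ref{lem:stokes}, it remains to check that $F=\chi e^{\xi\zeta}\tilde\varphi_\xi$, extended by zero outside the collar, is a quasipolynomial. For every $A$,
\[
e^{-n\cH}\bar\partial(Fe^{n\cH})=\bigO\big(|(\partial_x-D)F|+|x|^A(|\nabla F|+n|F|)\big).
\]
For $x\ge0$ we have $|e^{\xi\zeta}|e^{-n(\hat Q-H)/2}=E^{1/2}\le E_*$, and we conclude by \eqref{ext}, \eqref{tail} and \eqref{ampb}. For $x<0$ we have $\hat Q=H$. There we use \eqref{ext} together with the bounds $|x|^je^{\xi x}=\bigO(n^{-5\delta j})$ and $D^j\varphi_\xi=\bigO(n^{1+4\delta j})$, valid for every $j$.
\end{proof}

We turn to the low modes. The substitution $t=2n\sigma x$ shows that $n^{j+1}a_j(\theta,0)$ has an asymptotic power series in $\frac1n$, in the $C^\infty$ topology. Hence
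\[
n\sum_j\cA_0^{(j)}\sim\sum_{k\ge0}n^{-k}\mathsf A_k,
\]
where $\mathsf A_k$ is a differential operator on $\partial G$ of order at most $k$. The operator $\mathsf A_0$ is multiplication by $\mathsf a=\frac{hJ^2}{2\sigma}e^{\ff}$. We have $\re\mathsf a>0$ and
\begin{equation}\label{U}
\mathsf a\,d\theta=e^U|dz|,\qquad U=\ff+\ln(h/\eta).
\end{equation}
Let $\mathsf S$ and $P_+$ be the operators of Appendix \ref{app:szego}. Put $\mathsf S_0=\mathsf S$, $\mathsf S_0^{\rm loc}=\mathsf a^{-1}$ and, for $k\ge1$,
\[
\mathsf S_k=-\mathsf S\sum_{j=1}^k\mathsf A_j\mathsf S_{k-j},\qquad\mathsf S_k^{\rm loc}=-\mathsf a^{-1}\sum_{j=1}^k\mathsf A_j\mathsf S_{k-j}^{\rm loc}.
\]
Modulo smoothing operators, $\mathsf S=\mathsf a^{-1}P_+$ by Lemma \ref{lem:S}, and $P_+$ commutes with differential operators. By induction,
\begin{equation}\label{Rk}
\mathsf R_k:=\mathsf S_k-\mathsf S_k^{\rm loc}P_+\quad\text{is smoothing for all }k\ge0.
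\end{equation}
These operators depend on $n$ only through $\beta$. They are analytic in $(u,v)$.

\begin{lemma}[Low modes]\label{lem:low}
Let $\phi$ be a section on $\partial G$ with $D^j\phi=\bigO(n^{5\delta j})$ for all $j$, and let $\varphi=\sum_{k=0}^Mn^{1-k}\mathsf S_k\phi$, extended holomorphically to $G$. Then $F[\phi]\simeq\varphi$ in $G$, and $F[\phi]\simeq\tilde\varphi$ for $0\le x\le C/n$ in every collar.
\end{lemma}
\begin{proof}
By \eqref{Rk}, $\mathsf S_k$ loses at most $k$ derivatives in the Sobolev scale. So $\varphi$ is a $0$-amplitude on every $\Gamma$. Let $F=\varphi$ in $G$, and $F=\chi\tilde\varphi$ for $x\ge0$. This section is Lipschitz, and it is a quasipolynomial by \eqref{ext} and \eqref{tail}. Since $f$ is holomorphic in $G$, the defining property of $\mathsf S$ gives
\[
\int_{\partial G}\Big(\sum_{j=0}^k\mathsf A_j\mathsf S_{k-j}\phi\Big)\bar f\,d\theta=\begin{cases}\int_{\partial G}\phi\bar f\,d\theta,&k=0,\\0,&k\ge1.\end{cases}
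\]
Together with Lemma \ref{lem:stokes}, this yields $\langle Fe^{n\cH},p\rangle\simeq\int(\cA_0\varphi)\bar f\,d\theta\simeq\int\phi\bar f\,d\theta$. Now apply Lemma \ref{lem:corr}.
\end{proof}

\begin{lemma}[The kernel near the wall]\label{lem:dens}
There are smooth functions $r_{k,j}(\theta)$, which depend on $n$ only through $\beta$ and are bounded in $\beta$, such that for $0\le x\le C/n$
\[
\K(z,z)e^{-nH(z)}\simeq\frac1{2\pi}\sum_{\xi\in\mathcal J_\Gamma,\ \xi\ge0}e^{2\xi x}\tilde\varphi_\xi(x,\theta)+\sum_{k,j=0}^Mn^{1-k}x^jr_{k,j}(\theta).
\]
Moreover $r_{0,0}(\theta)=\mathsf R_0(\theta,\theta)$ is the diagonal of the kernel of $\mathsf R_0$ with respect to $d\theta$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:apriori} and \eqref{rep}, the left-hand side equals $\frac1{2\pi}\sum_{\xi\in\mathcal J_\Gamma}e^{\xi\bar\zeta}F[e_\xi](z)$ up to a negligible error. For $\xi>n^{5\delta}$ we use Lemma \ref{lem:high}. For $|\xi|\le n^{5\delta}$ we use Lemma \ref{lem:low}, and we split $\mathsf S_k$ according to \eqref{Rk}.

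The part containing $P_+$ vanishes for $\xi<0$. Let $0\le\xi\le n^{5\delta}$. Expanding $e^{2\xi x}$ in the definition of $a_j$ and using $e_\xi^{-1}De_\xi=D+\xi$, we find
\[
n\sum_j\cA_\xi^{(j)}\sim\sum_kn^{-k}e_\xi^{-1}\mathsf A_ke_\xi.
\]
The $k$-th coefficient is a polynomial in $\xi$ of degree at most $k$, so each order gains a factor $n^{5\delta-1}$. It follows that $e_\xi\varphi_\xi$ and $\sum_{k\le M}n^{1-k}\mathsf S_k^{\rm loc}e_\xi$ both agree, to order $M$, with the unique formal solution $\varphi$ of $\sum_kn^{-k-1}\mathsf A_k\varphi=e_\xi$. Since $\xi x=\bigO(n^{5\delta-1})$, this part contributes $e^{\xi\zeta}\tilde\varphi_\xi$ to $F[e_\xi]$, up to a negligible error.

What remains is $\frac1{2\pi}\sum_kn^{1-k}\sum_{|\xi|\le n^{5\delta}}e^{\xi x}\,\overline{e_\xi}\,\widetilde{\mathsf R_ke_\xi}$. Every $C^j$ norm of $\mathsf R_ke_\xi$ decays faster than any power of $|\xi|$. We may therefore expand $e^{\xi x}$ and extend the sum to all $\xi\in\beta_\Gamma+\Z$. This defines the $r_{k,j}$, and $r_{0,0}=\frac1{2\pi}\sum_\xi\overline{e_\xi}\,\mathsf R_0e_\xi=\mathsf R_0(\theta,\theta)$.
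\end{proof}

For real parameters, we let $V$ be the harmonic function \eqref{V} attached to the weight \eqref{U}.

\begin{lemma}[The derivatives in $v$]\label{lem:v}
The quantity $\partial_{v_k}\ln\cE_n-n\tau_k$ has an asymptotic power series in $\frac1n$. Its coefficients are bounded functions of $\beta$, analytic on $\mathcal U$. For real parameters, the first coefficient is $\cD(1_k,V)$.
\end{lemma}
\begin{proof}
Let $z$ lie in a compact subset of $G$, and let $c_n(z)=\int\frac{\K(w,w)}{z-w}\ww(w)\,d^2w$. For $P\in\mathcal P_n$, let $\mathcal TP$ be the representer of $p\mapsto\langle P/(z-\cdot),p\rangle$. Then $\operatorname{tr}\mathcal T=c_n(z)$. For $j\ge1$, the operator $\mathcal T$ maps $(w-z)^j$ to $-(w-z)^{j-1}$. Computing the trace in the basis $(w-z)^j$, we get $c_n(z)=(\mathcal T1)(z)$, and therefore
\begin{equation}\label{ward}
c_n(z)P(z)=P'(z)+(\mathcal TP)(z),\qquad P\in\mathcal P_n.
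\end{equation}
We take $P=p_F$, where $F$ is the quasipolynomial equal to $\Xi^{-1}$ in $G$ and to $\chi\Xi^{-1}$ for $x\ge0$. By Lemma \ref{lem:corr} and Cauchy's estimate, $P'/P\simeq n\cH'-\Xi'/\Xi$ at $z$.

Let $\phi_z(w)=\Xi(w)^{-1}/(z-w)$. This section is holomorphic near $\partial G$, so $\phi_z-\tilde\phi_z=\bigO(x^{M+1})$. Lemma \ref{lem:stokes} then gives $\langle P/(z-\cdot),p\rangle\simeq\int(\cA_0\phi_z)\bar f\,d\theta$. We compute $\mathcal TP$ by Lemma \ref{lem:low} and substitute in \eqref{ward}:
\begin{equation}\label{cn}
c_n(z)\simeq n\cH'(z)-\frac{\Xi'(z)}{\Xi(z)}+\Xi(z)\sum_{j,l=0}^Mn^{-j-l}(\mathsf S_j\mathsf A_l\phi_z)(z).
\end{equation}
By \eqref{diffid}, $\partial_{v_k}\ln\cE_n=\frac1{2\pi i}\oint c_n(z)dz$, where the cycle is the positively oriented boundary of $\Omega_k$ pushed slightly into $G$. The term $n\cH'$ contributes $n\tau_k$, and the expansion follows.

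For real parameters we have $\mathsf S\mathsf a=\Xi^{-1}\Pi_{U_\beta}\Xi$, in the notation of Appendix \ref{app:szego}. By \eqref{Pi} and the residue theorem, $\Xi(z)(\mathsf S\mathsf a\phi_z)(z)=-\mathsf k_{U_\beta}(z,z)$. So the term of order $1$ in \eqref{cn} is $-\partial V$. The cycle is oriented opposite to $\partial G$, and hence this term contributes $\frac1{4\pi}\int_{\partial\Omega_k}\dn V|dz|=\cD(1_k,V)$.
\end{proof}

The theta function now comes from the fact that the $\mathrm N(\Omega_k)$ are integers.

\begin{lemma}\label{lem:theta}
For real parameters and every smooth function $\phi$ on $\partial G$,
\[
\cD(\phi,V)=\cD(\phi,U)+\lambda[\phi]\cdot\nabla\ln\Theta(\Lambda_n+\lambda[\ff]).
\]
\end{lemma}
\begin{proof}
Let $\mathsf m$ be the map of Lemma \ref{lem:szego}(ii). We have $\lambda[2\ln|\Xi|]=-\beta$ and $n\tau-\beta\in\Z^g$, so
\begin{equation}\label{lamV}
n\tau+\lambda[V]=\mathsf m(n\tau+\lambda[U]),\qquad n\tau+\lambda[U]=\Lambda_n+\lambda[\ff].
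\end{equation}
We first determine $\mathsf m$. For $u=0$, Lemma \ref{lem:v} gives $\nabla_v\ln\cE_n=\mathsf m(\Lambda_n+\B v)+\bigO(\frac1n)$. Take the law of $(\mathrm N(\Omega_k))_{k=1}^g-\lfloor\Lambda_n\rfloor$ and tilt it exponentially by the bounded vector $\B^{-1}(\lfloor\Lambda_n\rfloor-\Lambda_n)$. The moment generating function $\mathcal M_n$ of the tilted law satisfies $\nabla\ln\mathcal M_n(v)\to\mathsf m(\B v)$ locally uniformly on $\R^g$. Hence these laws converge to a law $\mathsf P$ on $\Z^g$, whose moment generating function satisfies $\nabla\ln\mathcal M(v)=\mathsf m(\B v)$.

Let $\mathbf e_k$ be the standard basis of $\R^g$. Since $\mathsf m(\lambda+\mathbf e_k)=\mathsf m(\lambda)+\mathbf e_k$, there are constants $c_k>0$ with $\mathcal M(v+\B^{-1}\mathbf e_k)=c_ke^{v_k}\mathcal M(v)$. This says that
\[
\mathsf P(x)e^{x\cdot\B^{-1}\mathbf e_k}=c_k\mathsf P(x-\mathbf e_k),\qquad x\in\Z^g.
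\]
Thus $\mathsf P(x)$ is proportional to $e^{-\frac12x\cdot\B^{-1}x+w\cdot x}$ for some $w\in\R^g$. The mean of this law is the gradient of an even, strictly convex function of $w$. It equals $\mathsf m(0)=0$, so $w=0$. By \eqref{theta}, we conclude that
\begin{equation}\label{mform}
\mathsf m(\lambda)=\lambda+\B\nabla\ln\Theta(\lambda).
\end{equation}

Now let $s=\nabla\ln\Theta(\Lambda_n+\lambda[\ff])$ and $\psi=V-U-\sum_ks_k1_k$ on $\partial G$. By \eqref{lamV} and \eqref{mform}, $\lambda[\psi]=0$. So $\psi^G$ has a single-valued conjugate, and hence zero flux through every $\Gamma$. By Lemma \ref{lem:szego}(i), $\psi$ is locally constant on $\partial G$. Therefore $\cD(\psi,\psi)=0$, and so $\cD(\phi,\psi)=0$.
\end{proof}

It remains to treat the second integral in \eqref{diffid}. Fix $\ell$ and $\Gamma$, and let a dot denote $\partial/\partial u_{\ell,\Gamma}$. Since $\dot W$ is supported in $L_{\ell,\Gamma}$, Lemma \ref{lem:dens} and \eqref{ampb} give
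\begin{equation}\label{split}
\partial_{u_{\ell,\Gamma}}\ln\cE_n\simeq S_1+S_2,
\end{equation}
where
\begin{gather*}
S_1=\int_\Gamma\sum_{\xi\in\mathcal J_\Gamma,\ \xi\ge0}\ \sum_{k=0}^M\mathcal G^{(k)}\,\frac{d\theta}{2\pi},\qquad\mathcal G^{(k)}=\sum_{s=0}^k\frac{\dot a_s}{s!}D^s\varphi_\xi^{(k-s)},\\
S_2=\sum_{k,j=0}^Mn^{1-k}\int_\Gamma\dot a_j(\theta,0)\,r_{k,j}(\theta)\,d\theta.
\end{gather*}
The term $S_2$ has an asymptotic power series in $\frac1n$, with coefficients bounded in $\beta$. Its first coefficient is $\int_\Gamma\dot{\ff}\,\mathsf a\,\mathsf R_0(\theta,\theta)\,d\theta$. For real parameters, Lemma \ref{lem:szego}(iii) shows that the real part of this coefficient is
\begin{equation}\label{S2}
\cD(\dot{\ff},V)+\frac1{4\pi}\int_\Gamma\kappa\,\dot{\ff}\,|dz|-\Big(\frac12-\beta_\Gamma\Big)\int_\Gamma\dot{\ff}\,\frac{d\theta}{2\pi}.
\end{equation}

\begin{lemma}\label{lem:S1}
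The sum $S_1$ has an asymptotic expansion in $n$ and in $n^{-k}\ln n$, $n^{-k}$, $n^{-k-1/2}$, $k\ge0$, with coefficients analytic on $\mathcal U$. Only the coefficients of the $n^{-k}$ depend on $\beta$, and they are polynomials in $\beta_\Gamma$. For real parameters, the real part of the terms up to order $n^{-1/2}$ is the $u_{\ell,\Gamma}$-derivative of
\[
C_1n+C_2\ln n+\int_\Gamma\bigg\{\cc\,\T_1\ln\frac\pi\cc+\int_0^1\Big(\mathsf g-\frac{2\cc\,\T_1}y\Big)dy-\varrho_1\ln\T(1)\bigg\}d\nu+\Big(\frac12-\beta_\Gamma\Big)\int_\Gamma\ff\,\frac{d\theta}{2\pi}+\frac{C_4}{\sqrt n}.
\]
\end{lemma}
\begin{proof}
Let $y=1-\frac\xi{n\sigma}$. We use the notation $\varepsilon,\rr,R,\mu_j,\mathfrak S$ of Appendix \ref{app:sum}. By \eqref{q} and \eqref{W},
\[
a_j=\frac{e^{\mathsf v}hJ^2}{(2n\sigma)^{j+1}}(I_j+I_j^L),\qquad I_j=\int_0^{2n\sigma X}t^je^{-yt}w(t)\,dt,\qquad I_j^L=\sum_{l=1}^m\omega_l\int_0^{2n\sigma x_l}t^je^{-yt}w(t)\,dt,
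\]
where
\begin{equation}\label{w}
w(t)=\frac{\varrho(x,\theta)}{\varrho(0,\theta)}e^{-nq}=\exp\Big(-\frac{\cc\,t^2}n+\frac{\varrho_1t}n-\frac{\cc_3t^3}{n^2}+\bigO\Big(\frac{t^2}{n^2}+\frac{t^4}{n^3}\Big)\Big).
\end{equation}

We first check that $\mathcal G^{(k)}\in R\mathfrak S$. The functions $I_j^L$ and $\dot I_j^L$ have power series in $\frac1n$ with coefficients smooth in $(\theta,y)$, so they belong to $\mathfrak S$. In $I_j$, expand $w(t)e^{\cc t^2/n}$ in powers of $x$ and $nx^3$, both of which are $\bigO(n^{-1/2+6\delta})$. Then extend the integration to $+\infty$, at a cost $\bigO(e^{-cn^{4\delta}})$. This expresses $RI_j$ through the $\mu_l$ to any accuracy, so $RI_j\in\mathfrak S$. Since $R-y=\bigO(n^{-1/2+\delta})$ and $I_0^L=\frac{\T(y)-1}y+\bigO(\frac1n)$, we also obtain
\[
D^k\big(R(I_0+I_0^L)-\T(y)\big)=\bigO(n^{-\frac13+4\delta k}),\qquad k\ge0.
\]
As $\T$ is bounded away from $0$, a geometric series gives $1/a_0\in R\mathfrak S$. The operators $\cA_\xi^{(j)}$ map $R\mathfrak S$ to $\mathfrak S$. Hence $\varphi_\xi^{(k)}$ and $\mathcal G^{(k)}$ belong to $R\mathfrak S$, and Lemma \ref{lem:sum} applies.

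For fixed $y>0$, the ratios $D^la_j/a_0$ and $\dot a_j/a_0$ are $\bigO(n^{-j})$. For fixed $Y=y/\varepsilon$, they are $\bigO(\varepsilon^j)$ and $\bigO(\varepsilon^{2j+1})$, respectively. Thus the outer expansion of $\mathcal G^{(k)}$ starts at $n^{-k}$ and its inner expansion at $\varepsilon^{k+1}$, or later. The first outer coefficient of $\mathcal G^{(0)}$ is $\dot\T/\T$, which has no residue. This gives the stated form of the expansion. It also shows that the terms $k\ge2$ contribute $\bigO(\frac{\ln n}n)$. For real parameters, $\mathcal G^{(1)}$ is purely imaginary, because each of its terms contains $D$ exactly once.

We are left with $\mathcal G^{(0)}=\dot\Phi$, where $\Phi=\ln(1+I_0^L/I_0)$. For fixed $y>0$, \eqref{w} gives
\[
I_0+I_0^L=\frac{\T}y+\frac1n\bigg(\sum_l\omega_l\hat t_le^{-t_ly}-\cc\Big(\frac{\T}y\Big)''-\varrho_1\Big(\frac{\T}y\Big)'\bigg)+\bigO(n^{-2}),
\]
and $I_0$ is obtained by setting all $\omega_l=0$. The first outer coefficients of $\Phi$ are therefore
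\[
\Phi_0=\ln\T,\qquad\Phi_1=\mathsf g-\varrho_1\T'/\T,\qquad\text{with }\Res\Phi_1=2\cc\,\T_1.
\]
For fixed $Y$, we have $I_0^L=\T_1-\frac12\varepsilon Y\T_2+\bigO(\varepsilon^2)$ and $1/I_0=R\,(1-\varrho_1\mu_1/n+\cc_3\mu_3/n^2+\bigO(\varepsilon^2))$. By \eqref{murec} and the identity $\rr'=2\rr(\rr-Y)$, the first inner coefficients of $\Phi$ are $\Psi_1=\T_1\rr$ and
\[
\Psi_2=-\frac{\T_2}2Y\rr-\frac{\T_1^2}2\rr^2+\frac{\cc_3\T_1}{4\cc^2}\big((1+Y^2)\rr'-Y\rr\big)-\frac{\varrho_1\T_1}{4\cc}\rr'.
\]
Since $\rr=-\frac12(\ln\operatorname{erfc})'$, we have $\fp\int\rr=\frac12\ln(2\sqrt\pi)$. By definition, $\fp\int Y\rr=\mathcal I$. The expansion of $\rr$ at $+\infty$ contains only odd powers. Hence $\fp\int\rr'=0$, $\fp\int\rr^2=\mathcal I$ and, after an integration by parts, $\fp\int Y^2\rr'=-2\mathcal I$. It follows that
\begin{gather*}
\ln\frac1\varepsilon\,\Res\Phi_1+n\varepsilon^2\fp\!\int\Psi_1=\cc\,\T_1\ln\frac{\pi n}\cc,\\
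n\varepsilon^3\fp\!\int\Psi_2=-\frac{4\mathcal I\cc^{3/2}}{\sqrt n}\Big(\T_2+\T_1^2+\frac{3\cc_3}{2\cc^2}\T_1\Big).
\end{gather*}
The first endpoint term in Lemma \ref{lem:sum} is $(\frac12-\beta_\Gamma)\ln\T(1)$. We conclude by integrating in $\theta$, using $\sigma\frac{d\theta}{2\pi}=d\nu$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:v}, \eqref{split} and Lemma \ref{lem:S1}, every first partial derivative of $\ln\cE_n$ has an expansion of the form \eqref{main}, with coefficients analytic on $\mathcal U$. Each coefficient is independent of $M$ once $M$ is large. Since $\cE_n(\bar u,\bar v)=\overline{\cE_n(u,v)}$, the expansions remain valid when every coefficient $c(u,v)$ is replaced by $\frac12\big(c(u,v)+\overline{c(\bar u,\bar v)}\big)$. For real parameters this amounts to taking real parts. Integrating along the segment from $0$ to $(u,v)$, we obtain an expansion of $\ln\cE_n$ of the form \eqref{main}.

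We now identify its first terms for real parameters. When \eqref{S2} is added to the result of Lemma \ref{lem:S1}, the terms containing $\beta_\Gamma$ cancel. Moreover,
\[
\frac\kappa{4\pi}|dz|-\varrho_1\,d\nu=-\frac1{4\pi}(\kappa+\dn\ln h)|dz|.
\]
By Lemma \ref{lem:theta} and \eqref{U}, the terms $\cD(\dot{\ff},V)$ and $\cD(1_k,V)$ are the derivatives of
\[
\tfrac12\cD(\ff,\ff)+\cD(\ff,\ln(h/\eta))+\mathcal F_n
\]
with respect to $u_{\ell,\Gamma}$ and $v_k$. Hence, up to order $n^{-1/2}$, our expansion of the gradient of $\ln\cE_n$ is the gradient of $C_1n+C_2\ln n+C_3+\mathcal F_n+C_4/\sqrt n$. This expression vanishes at the origin, which proves the formulas for real parameters. They extend to $\mathcal U$ by analyticity. In particular $\mathcal F_n$ extends analytically, so $\Theta(\Lambda_n+\lambda[\ff])\neq0$ on $\mathcal U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:opt}]
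Near $|z|=\rho_k$ we take $z=\rho_ke^{(-1)^k\zeta}$, and we take $\cH_0$ constant. Then the $a_j$ do not depend on $\theta$, so $\mathcal G^{(j)}=0$ for $j\ge1$. By Lemma \ref{lem:sum}, $C_{2,1}=\frac12\sum_k\sigma_k\Res\Phi_2$, where $\Phi_2$ is the outer coefficient of $n^{-2}$ in $\Phi$.

Here $\ln\varrho$ is linear in $x$. Its only effect is the shift $y\to y-\varrho_1/n$, which adds $y$-derivatives to $\Phi_2$ and does not change the residue. We may thus set $\varrho_1=0$, and then
\[
\frac1{I_0}=y+\frac{2\cc}{ny}+\frac1{n^2}\Big(\frac{6\cc_3}{y^2}-\frac{8\cc^2}{y^3}\Big)+\bigO(n^{-3}).
\]
At $y=0$, the coefficient of $\frac1n$ in $I_0^L$ is $\sum_l\omega_l\hat t_l-\frac\cc3\T_3$. Write $\frac{\T-1}{y\T}=b_0+b_1y+b_2y^2+\dots$, so that $b_0=\T_1$, $b_1=-\frac12\T_2-\T_1^2$ and $b_2=\frac16\T_3+\T_1\T_2+\T_1^3$. Expanding $\ln(1+I_0^L/I_0)$, we find
\begin{align*}
\Res\Phi_2&=2\cc\Big(\sum_l\omega_l\hat t_l-\frac\cc3\T_3\Big)+6\cc_3b_1-8\cc^2b_2-4\cc^2b_0b_1\\
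&=2\cc\sum_l\omega_l\hat t_l-3\cc_3(\T_2+2\T_1^2)-2\cc^2(\T_3+3\T_1\T_2+2\T_1^3).
\end{align*}
Inserting \eqref{MLdata} gives the formula for $C_{2,1}$. If $t_\ell>0$ on $\Gamma$ and all parameters except $u_{\ell,\Gamma}$ vanish, then $C_{2,1}$ is a polynomial of degree exactly $3$ in $e^{u_{\ell,\Gamma}}-1$.
\end{proof}

\appendix

\section{Balayage onto the wall}\label{app:bal}

The facts in this appendix are standard; compare \cite{ChBal,CW}. The cycles $\partial\Omega_1,\dots,\partial\Omega_g$ form a homology basis of $\overline G$. Hence, for real smooth $\phi$, the function $\phi^G$ has a single-valued conjugate if and only if $\lambda[\phi]=0$. Also $\lambda[2\ln|z-o_k|]=-\mathbf e_k$, because $\mathbf n$ points into $\Omega_k$.

\begin{lemma}\label{lem:bal}
We have $\eta>0$, and $H-2\sum_k\tau_k\ln|z-o_k|$ has a single-valued conjugate in $G$. There is a subharmonic function $\hat Q$ on $\C$ with the following properties: $\hat Q=H$ in $G$, $\hat Q=Q$ at the points of $\C\setminus G$ near $\partial G$, $\hat Q=2\ln|z|+\bigO(1)$ at infinity, and for all large $n$
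\begin{equation}\label{dom}
he^{-nQ}\le Ce^{-n\hat Q}|z|^{-2\gamma}(1+|z|^2)^{\gamma-1}\quad\text{a.e.\ on }\C\setminus G.
\end{equation}
\end{lemma}
\begin{proof}
By \cite[Theorem I.1.3]{ST}, there is a constant $c$ such that $\check Q=c+2\int\ln|\cdot-w|\,d\mu(w)$ satisfies $\check Q\le Q$ quasi-everywhere and $\check Q\ge Q$ on $S$. Near $\partial G$ both functions are subharmonic and agree almost everywhere, so they agree everywhere. Let $\hat Q$ be the Poisson modification of $\check Q$ in $G$.

The function $H-\check Q$ is superharmonic in $G$, strictly so near $\partial G$, and it vanishes on $\partial G$. Hopf's lemma gives $\eta>0$. The jump of $\dn\hat Q$ across $\partial G$ is $\eta$, so $\frac1{4\pi}\Delta\hat Q=\mu_h$. By Gauss's theorem, $\lambda[H]=-\tau$, which gives the claim about the conjugate. Finally, outside $G$ we have $Q-\hat Q\ge0$ almost everywhere, and $Q-\hat Q\ge c'\ln|z|$ for large $|z|$, with $c'>0$. Together with (A3), this proves \eqref{dom}.
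\end{proof}

\section{Weighted Szeg\H o projections}\label{app:szego}

An operator on $\partial G$ is \emph{smoothing} if it has a $C^\infty$ kernel. Let $\mathcal C$ be the Cauchy projection of $L^2(\partial G)$ onto the Hardy space $H^2(G)$; see \cite{Bell}. Then $\Xi^{-1}\mathcal C\Xi$ projects the square integrable sections onto $\mathscr H=\Xi^{-1}H^2(G)$. Let $P_+$ be the projection onto the modes $\xi\ge0$ on every $\Gamma$. It is the sum of $\frac12$ and the principal value operator with kernel
\begin{equation}\label{Pplus}
\frac1{2\pi}\frac{e^{i\beta_\Gamma(\theta-\theta')}}{1-e^{i(\theta-\theta')}}=\frac1{2\pi i(\theta'-\theta)}+\frac{\frac12-\beta_\Gamma}{2\pi}+\bigO(\theta'-\theta).
\end{equation}
So its commutators with smooth functions are smoothing. By Plemelj's formula, $\Xi^{-1}\mathcal C\Xi-P_+$ is smoothing as well.

We use the Kerzman--Stein identity \cite{KS}: if $\mathcal C'$ is a bounded projection in a Hilbert space, then the orthogonal projection onto its range is $\mathcal C'(1+\mathcal C'-\mathcal C'^*)^{-1}$. For $\mathcal C'=\Xi^{-1}\mathcal C\Xi$ and any smooth positive weight, $\mathcal C'-\mathcal C'^*$ is skew-adjoint and smoothing. Hence the orthogonal projection onto $\mathscr H$ differs from $P_+$ by a smoothing operator. All bounds are uniform in $\beta$, since the kernels depend smoothly on $(\beta,\beta_\Gamma)$, which stays in a compact set.

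\begin{lemma}\label{lem:S}
Let $\mathsf a$ be smooth on $\partial G$ with $\re\mathsf a>0$. For every section $\phi\in L^2$ there is a unique $\mathsf S\phi\in\mathscr H$ such that $\int\mathsf a(\mathsf S\phi)\bar f\,d\theta=\int\phi\bar f\,d\theta$ for all $f\in\mathscr H$. The operator $\mathsf S-\mathsf a^{-1}P_+$ is smoothing, uniformly in $\beta$, and it depends analytically on $\mathsf a$.
\end{lemma}
\begin{proof}
Let $P$ be the orthogonal projection onto $\mathscr H$ in $L^2(d\theta)$. The operator $T=P\mathsf aP+1-P$ has real part bounded below by a positive constant. So it is invertible, and $\mathsf S=T^{-1}P$. Let $T'=P\mathsf a^{-1}P+1-P$. Since $[P,\mathsf a]$ is smoothing, so are $R_1=1-TT'$ and $R_2=1-T'T$. The claim follows from $T^{-1}=T'+T'R_1+R_2T^{-1}R_1$.
\end{proof}

For real smooth $U$, let $\Pi_U$ be the orthogonal projection onto $H^2(G)$ in $L^2(e^U|dz|)$. The case $\beta=0$ of the above shows that
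\begin{equation}\label{Pi}
(\Pi_U\phi)(z)=\frac1{2\pi i}\int_{\partial G}\phi(w)\Big(\frac1{w-z}+\mathsf k_U(w,z)\Big)dw
\end{equation}
with $\mathsf k_U$ smooth. The operator $\Pi_U-\mathcal C$ maps into $H^2(G)$ and annihilates $H^2(G)$. Therefore $\mathsf k_U$ extends holomorphically to $G$ in each variable.

\begin{lemma}\label{lem:szego}
{\rm(i)} We have $\mathsf k_U(z,z)=\partial V_U(z)$, where $V_U$ is real and harmonic in $G$, and $V_U-U$ is locally constant on $\partial G$.

{\rm(ii)} There is a continuous map $\mathsf m:\R^g\to\R^g$ such that $\lambda[V_U]=\mathsf m(\lambda[U])$ for all $U$. It satisfies $\mathsf m(\lambda+\mathbf e_k)=\mathsf m(\lambda)+\mathbf e_k$ and $\mathsf m(0)=0$.

{\rm(iii)} Let $\mathsf a\,d\theta=e^U|dz|$ and $\mathsf R_0=\mathsf S-\mathsf a^{-1}P_+$, and set
\begin{equation}\label{V}
U_\beta=U-2\ln|\Xi|,\qquad V=V_{U_\beta}+2\ln|\Xi|.
\end{equation}
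Then $\re\big(\mathsf a\,\mathsf R_0(\theta,\theta)\big)=\frac J{4\pi}(\kappa+\dn V)-\frac1{2\pi}(\frac12-\beta_\Gamma)$ on $\Gamma$.
\end{lemma}
\begin{proof}
(i) Let $\mathbf t$ be the unit tangent, and let $s,s'$ be the arclength parameters of $z,w$. The operator $e^{U/2}\Pi_Ue^{-U/2}$ is self-adjoint in $L^2(|dz|)$. Near the diagonal, its kernel is
\[
\frac1{2\pi i}\Big(\frac1{s'-s}+\frac{i\kappa}2-\frac12\partial_sU+\mathsf k_U(z,z)\mathbf t\Big)+\bigO(s'-s).
\]
The constant term must be real. Thus $2\re(\mathsf k_U(z,z)dz)=dU$ along $\partial G$. In particular, the closed form $2\re(\mathsf k_U(z,z)dz)$ has no periods in $G$. We let $V_U$ be a primitive.

(ii) If $\phi\in C^\infty(\overline G)$ is holomorphic and zero-free, then $\Pi_{U+2\ln|\phi|}=\phi^{-1}\Pi_U\phi$. Hence $\partial V_{U+2\ln|\phi|}=\partial V_U+\phi'/\phi$. Two weights with the same $\lambda[U]$ differ by $2\ln|\phi|$, where $\phi$ has a single-valued logarithm. So $\mathsf m$ is well defined. It is continuous, as one sees from the Kerzman--Stein identity with $U=\sum c_k1_k$. The choice $\phi=1/(z-o_k)$ gives the translation rule.

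For $U=0$, the antiunitary involution $\phi\mapsto\overline{\phi\mathbf t}$ exchanges $H^2(G)$ and its orthogonal complement \cite{Bell}. It therefore conjugates $\Pi_0$ to $1-\Pi_0$. Since $\Pi_0$ is self-adjoint, this means that $\mathsf k_0(w,z)=-\mathsf k_0(z,w)$. Thus $\mathsf k_0(z,z)=0$ and $\mathsf m(0)=0$.

(iii) The operator $\mathsf S\mathsf a$ is the orthogonal projection onto $\mathscr H$ in $L^2(e^U|dz|)$, so it equals $\Xi^{-1}\Pi_{U_\beta}\Xi$. Its kernel with respect to $d\theta'$ is
\[
\frac1{2\pi i}\Big(\frac1{\theta'-\theta}+\frac{z''}{2z'}+z'\partial V\Big)+\bigO(\theta'-\theta).
\]
Here $\im(z''/z')=J\kappa$ and $\im(z'\partial V)=\frac J2\dn V$. The kernel of $\mathsf a^{-1}P_+\mathsf a$ is \eqref{Pplus} plus the purely imaginary term $\frac{\partial_\theta\mathsf a}{2\pi i\mathsf a}$, up to $\bigO(\theta'-\theta)$. The difference of the two kernels is the kernel of $\mathsf R_0\mathsf a$, and the claim follows.
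\end{proof}

\section{A summation formula with two scales}\label{app:sum}

Let $\varepsilon=2\sqrt{\cc/n}$ and $-n^{-1/2+\delta}/\sigma\le y\le1$. Define
\[
\rr(Y)=\frac{e^{-Y^2}}{\sqrt\pi\operatorname{erfc}(Y)},\qquad R=\Big(\int_0^\infty e^{-yt-\cc t^2/n}dt\Big)^{-1}=\varepsilon\,\rr(y/\varepsilon),\qquad\mu_j=R\int_0^\infty t^je^{-yt-\cc t^2/n}dt.
\]
The function $\rr$ and its derivatives have Gaussian decay at $-\infty$. At $+\infty$, it has an expansion $\rr\sim Y+\frac1{2Y}+\cdots$ in odd powers, which can be differentiated. Integration by parts gives
\begin{equation}\label{murec}
\frac{2\cc}n\mu_1=R-y,\qquad\frac{2\cc}n\mu_{j+1}=j\mu_{j-1}-y\mu_j\quad(j\ge1).
\end{equation}

Let $\mathfrak S$ be the set of functions $\Phi(\theta,y;n)$ with the following property. For all $A$ and $k$, there is a finite sum $\sum n^a\phi_{a,j}(\theta,y)R^j$ which approximates $\Phi$ and its first $k$ derivatives in $\theta$ uniformly within $\bigO(n^{-A})$. Here $a\in\Z$, $j\ge0$, and the $\phi_{a,j}$ are independent of $n$ and smooth for $y$ near $[0,1]$. Then $\mathfrak S$ is an algebra. It contains the $\mu_j$ by \eqref{murec}. Since $\partial_\theta R=R\mu_2\,\partial_\theta\cc/n$, the sets $\mathfrak S$ and $R^{\pm1}\mathfrak S$ are stable under $D$.

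Every $\Phi\in R\mathfrak S$ has an \emph{outer} and an \emph{inner} expansion,
\[
\Phi\sim\sum_an^{-a}\Phi_a(y)\quad(y\in(0,1]\text{ fixed}),\qquad\Phi\sim\sum_k\varepsilon^k\Psi_k(Y)\quad(Y=y/\varepsilon\text{ fixed}).
\]
Each $\Phi_a$ is a smooth function divided by a power of $y$, and $\Res\Phi_a$ denotes its coefficient of $y^{-1}$ at $0$. Each $\Psi_k$ is $\rr$ times a polynomial in $Y$ and $\rr$. The finite parts $\fp\int\Phi_a$ and $\fp\int\Psi_k$ are the constant terms in the expansions, in powers of $s$ and $\ln s$, of $\int_s^1\Phi_a\,dy$ as $s\to0$ and of $\int_{-\infty}^s\Psi_k\,dY$ as $s\to+\infty$.

The next lemma combines the Euler--Maclaurin formula with an elementary case of the singular asymptotics lemma of Br\"uning and Seeley \cite{BS}. We write $B_j$ for the Bernoulli polynomials.

\begin{lemma}\label{lem:sum}
Let $\Phi\in R\mathfrak S$. As $n\to+\infty$, uniformly in $\theta$ and $\beta_\Gamma$,
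\begin{align*}
\sum_{\xi\in\mathcal J_\Gamma,\ \xi\ge0}\Phi\Big(1-\frac\xi{n\sigma}\Big)\sim{}&n\sigma\sum_an^{-a}\Big(\fp\!\int\Phi_a+\ln\frac1\varepsilon\,\Res\Phi_a\Big)+n\sigma\sum_k\varepsilon^{k+1}\fp\!\int\Psi_k\\
&-\sum_a\sum_{j\ge1}n^{-a}\frac{B_j(\beta_\Gamma)}{j!}\frac{\Phi_a^{(j-1)}(1)}{(-n\sigma)^{j-1}}.
\end{align*}
\end{lemma}
\begin{proof}
Changing $\Phi$ by $\bigO(n^{-A})$ changes the sum by $\bigO(n^{1-A})$, and does not affect the $\Phi_a$ with $a<A$ or the $\Psi_k$ with $k<2A$. By linearity we may thus assume that $\Phi=\phi(y)R^l$ with $l\ge1$.

The $j$-th derivative of $\Phi$ in $\xi$ is $\bigO(n^{-j/2})$, and it is $\bigO(e^{-cn^{2\delta}})$ near $\xi_{\max}$. The Euler--Maclaurin formula therefore expresses the sum as $n\sigma\int\Phi\,dy$ plus the stated endpoint terms.

To expand the integral, write $\rr^l\sim\sum_{j\ge0}h_jY^{l-2j}$ at $+\infty$, so that the outer expansion of $R^l$ is $\sum_jh_j\varepsilon^{2j}y^{l-2j}$. If $\phi=y^k$, then up to an exponentially small error the integral equals
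\[
\varepsilon^{k+l+1}\int_{-\infty}^{1/\varepsilon}Y^k\rr^l\,dY\sim\varepsilon^{k+l+1}\fp\!\int Y^k\rr^l+\sum_j\frac{h_j\varepsilon^{2j}}{k+l+1-2j},
\]
where a term with vanishing denominator is replaced by $h_j\varepsilon^{2j}\ln\frac1\varepsilon$. This is the claimed formula. By Taylor's theorem, it remains to treat $\phi=y^k\phi_k(y)$ with $\phi_k$ smooth and $k$ arbitrarily large. On all of $\R\setminus\{0\}$ we have
\[
\rr^l=1_{Y>0}\sum_{2j\le k+l}h_jY^{l-2j}+\bigO(|Y|^{-k}).
\]
Hence the integral equals $\sum_{2j\le k+l}h_j\varepsilon^{2j}\int_0^1\phi\,y^{l-2j}dy+\bigO(\varepsilon^{k+l})$. This agrees with the claimed formula up to $\bigO(\varepsilon^{k+l})$.
\end{proof}

\end{document}
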